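\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Association schemes of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Association scheme, polynomial growth, nilpotent group, Schur ring, Weisfeiler--Leman algorithm}
\subjclass[2020]{05E30, 20F65, 20F18, 05C63}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{Step}{Step}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}
\newtheorem{eg}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
\newtheorem{aid}{Note}[section]

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dens}{dens}
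\newcommand{\quot}{\overline}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\begin{abstract}
Let $X$ be an association scheme whose relations have finite valency, and suppose that finitely many of the relations form a connected graph of polynomial growth. We prove that, once finite blocks are collapsed, the relations of~$X$ are the orbitals of a virtually nilpotent group. (No automorphisms are assumed to exist, and the valencies are not assumed to be bounded.) Hence a graph of polynomial growth is quasi-isometric to a nilpotent group whenever the Weisfeiler--Leman algorithm splits its vertices into only finitely many classes. We also classify the Schur rings over~$\ZZ^n$, and over every other torsion-free, nilpotent group: all of them are orbit rings. For schemes that come from a permutation group, the structure theorem is due to M.\,Gromov and V.\,I.\,Trofimov.
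\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A graph can be very regular without having any symmetry. For instance, there are strongly regular graphs whose automorphism group is trivial, although the (two-dimensional) Weisfeiler--Leman algorithm gives all of their vertices the same colour. We prove that, under polynomial growth, regularity of this kind is enough to force the large-scale geometry of a group:

\begin{thm} \label{GraphThm}
Suppose $\Sigma$ is a connected, locally finite graph of polynomial growth, whose vertices receive only finitely many Weisfeiler--Leman colours. Then $\Sigma$ is quasi-isometric to a finitely generated, nilpotent group. In particular, there is an integer~$d$ such that the balls of radius~$n$ have size comparable to~$n^d$.
\end{thm}

The Weisfeiler--Leman colours are recalled in Definition~\ref{WLDefn}. Theorem~\ref{GraphThm} comes from a more precise statement about association schemes.

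\begin{defn}
A \emph{scheme} is a nonempty set~$X$ with a partition of $X \times X$ into relations, called \emph{colours}, that has the following properties. (We write $c(x,y)$ for the colour that contains $(x,y)$.)
\begin{itemize}
\item The diagonal is a colour, and the reverse~$A^*$ of any colour~$A$ is a colour.
\item The set $A(x) = \{\, y \mid (x,y) \in A \,\}$ is finite, for every colour~$A$ and point~$x$.
\item For all colours $A$ and~$B$, the number of points~$z$ with $c(x,z) = A$ and $c(z,y) = B$ depends only on $c(x,y)$. These are the \emph{intersection numbers}.
\end{itemize}
A \emph{generating relation} is a reflexive, symmetric union~$S$ of finitely many colours, such that the graph $(X,S)$ is connected. The scheme has \emph{polynomial growth} if it has a generating relation whose balls of radius~$n$ have size bounded by a polynomial in~$n$.
\end{defn}

\begin{defn}
A \emph{congruence} on a scheme~$X$ is an equivalence relation~$E$ that is a union of colours. It is \emph{normal} if $A(y)$ and $A(y')$ meet the same $E$-classes, for every colour~$A$ and every $(y,y') \in E$. In that case, the images of the colours make the set $X/E$ of classes into a scheme (see Lemma~\ref{Quotient}).
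\end{defn}

\begin{thm} \label{MainThm}
Let $X$ be a scheme of polynomial growth. Then there exist
\begin{itemize}
\item a normal congruence~$F$ on~$X$ with finite classes, and
\item a finitely generated, virtually nilpotent group~$\Gamma$ of permutations of $X/F$ with finite point stabilizers,
\end{itemize}
such that the colours of $X/F$ are precisely the orbits of~$\Gamma$ on ordered pairs.
\end{thm}

\begin{rem}
When the colours of~$X$ are assumed to be the orbits of a group on ordered pairs, Theorem~\ref{MainThm} is V.\,I.\,Trofimov's extension \cite{Trofimov} of Gromov's theorem on polynomial growth \cite{Gromov}. We use that case in the proof. Its later refinements, such as the finitary theorem of R.\,Tessera and M.\,Tointon \cite{TesseraTointon}, also start from a transitive group. Here the task is to produce the group from the intersection numbers.
\end{rem}

Neither the finite classes nor the assumption on growth can be omitted:

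\begin{eg} \label{Examples}
Let $\Theta$ be a strongly regular graph that is not vertex-transitive, such as a Chang graph. It defines a scheme with three colours (equal, adjacent, non-adjacent).
\begin{enumerate}
\item Colour a pair in $\ZZ \times \Theta$ by the difference of its first coordinates and the colour of its second coordinates. This is a scheme of linear growth whose automorphism group is not transitive.
\item Glue red and blue copies of~$\Theta$ together in a tree-like fashion, so that each vertex lies in one copy of each kind. This yields a scheme of exponential growth for which the conclusion of Theorem~\ref{MainThm} is false (see Note~\ref{TreeNote}).
\end{enumerate}
\end{eg}

Our main application is to the classification problem for Schur rings over infinite groups.

\begin{defn}[{\cite[\S2]{BBM}}]
Suppose a group~$G$ is partitioned into finite \emph{basic sets}, such that $\{e\}$ is basic and the inverse of each basic set is basic. If the sums of the basic sets span a subring of~$\QQ G$, then this subring is a \emph{Schur ring} over~$G$. It is an \emph{orbit ring} if the basic sets are the orbits of a group of automorphisms of~$G$.
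\end{defn}

\begin{thm} \label{SchurThm}
Every Schur ring over a torsion-free, locally nilpotent group is an orbit ring. In particular, the Schur rings over\/~$\ZZ^n$ are precisely the rings of invariants of the finite subgroups of\/ $\mathrm{GL}_n(\ZZ)$.
\end{thm}

If there is torsion, the same description is valid after the torsion is factored out.

\begin{thm} \label{SchurTorsion}
Assume
\begin{itemize}
\item $G$ is a finitely generated, nilpotent group,
\item $N$ is the torsion subgroup of~$G$, and
\item a Schur ring over~$G$ is given.
\end{itemize}
Then $N$ is a union of basic sets, and the images of the basic sets in $G/N$ are the orbits of a finite group of automorphisms of $G/N$.
\end{thm}

The proof of Theorem~\ref{MainThm} also shows that many Cayley graphs can be recognized by counting alone.

\begin{cor} \label{Identify}
Let $\Sigma$ be a connected Cayley graph of finite valency on a torsion-free, virtually nilpotent group. Then every connected, locally finite graph with the same Weisfeiler--Leman colours as~$\Sigma$ is isomorphic to~$\Sigma$.
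\end{cor}

\begin{rems} \
\begin{enumerate}
\item For~$\ZZ$, and more generally for subgroups of~$\QQ$, Theorem~\ref{SchurThm} was proved by N.\,Bastian, J.\,Brewer, and A.\,Misseldine \cite{BBM}. The Schur rings over $\ZZ \times \ZZ_3$ were classified by G.\,Chen and J.\,He \cite{ChenHe}.

\item As far as we know, the classification over~$\ZZ^n$ was open for every $n \ge 2$. G.\,Chen, J.\,He, and Z.\,Wu \cite{ChenHeWu} treated~$\ZZ^2$ under the extra assumption that one direct factor is a union of basic sets. They list eight types, and describe one of these as not being traditional. Since orbit rings are traditional, Theorem~\ref{SchurThm} leaves no room for such an exception. In view of this disagreement, Note~\ref{GaloisNote} gives a second, independent proof for~$\ZZ^n$.

\item D.\,W.\,Morris, J.\,Morris, and G.\,Verret \cite{MMV} proved that isomorphisms of connected Cayley graphs of finite valency on nilpotent groups are affine modulo torsion. This yields Theorem~\ref{SchurTorsion} for those Schur rings that are already known to come from a group of graph automorphisms, and we use it for that purpose.

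\item Theorem~\ref{GraphThm} is false for the one-dimensional Weisfeiler--Leman algorithm, which gives a single colour to the vertices of any regular graph. (There are cubic graphs that are quasi-isometric to a ray.)
\end{enumerate}
\end{rems}

The central step of the proof resembles, in outline, the argument of \cite[Prop.~4.1]{MMV}, which builds on work of A.\,A.\,Ryabchenko and C.\,L\"oh. To show that a canonical relation generates finite classes, one passes to the graph of that relation, finds a homogeneous line in it, and obtains a contradiction by counting along the line. Here the relation consists of the pairs of points that a positive proportion of~$X$ is unable to tell apart. In \cite{MMV} the line comes from an order on a group. We have no group at the outset, so we first construct one from a harmonic map.

Section~\ref{TwinFreeSect} treats schemes in which there are no such pairs, and Theorem~\ref{MainThm} is reduced to that case in Section~\ref{TwinSect}. The remaining results are deduced in Section~\ref{ApplSect}.

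\section{Preliminaries} \label{PrelimSect}

We begin with the case of Theorem~\ref{MainThm} in which a group is available.

\begin{thm}[Trofimov {\cite[Thm.~2]{Trofimov}}, in the form of {\cite{Woess}, \cite[Thm.~2.1]{TesseraTointon}}] \label{Trofimov}
Assume
\begin{itemize}
\item $\Sigma$ is a connected, locally finite graph of polynomial growth, and
\item $G$ is a vertex-transitive group of automorphisms of~$\Sigma$.
\end{itemize}
Then $G$ has a normal subgroup~$\Lambda$ with finite orbits, such that the group induced by~$G$ on the set of $\Lambda$-orbits is finitely generated and virtually nilpotent, and has finite point stabilizers. In particular, $\Sigma$ is quasi-isometric to a finitely generated, nilpotent group.
\end{thm}

\begin{notation*}
Let $X$ be a scheme.
\begin{itemize}
\item $\Aut X$ is the group of permutations of~$X$ that preserve every colour.
\item A function on $X \times X$ is \emph{radial} if it is constant on each colour. The matrix product of two radial functions is radial, provided that one of them is supported on finitely many colours.
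\item $RR'$ is the set of pairs $(x,y)$ such that $(x,z) \in R$ and $(z,y) \in R'$ for some~$z$. If $R$ and~$R'$ are unions of colours, then so is $RR'$. Hence the equivalence relation $\langle R \rangle$ generated by~$R$ is a congruence.
\item When a generating relation~$S$ is given, distances, walks, and the balls $B(x,n)$ refer to the graph $(X,S)$. Distance is radial.
\item $|A(x)|$ is an intersection number, so it does not depend on~$x$. Therefore every colour occurs at every point, and $\beta(n) = |B(x,n)|$ does not depend on~$x$.
\item A congruence~$E$ is \emph{locally finite} if every finite set of colours in~$E$ generates a congruence with finite classes.
\end{itemize}
\end{notation*}

Every class of a congruence is a scheme, with the restricted colours. Quotients behave as they do for finite schemes.

\begin{lem} \label{Quotient}
Let $E$ be a normal congruence on a scheme~$X$, and use bars for images in $X/E$.
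\begin{enumerate}
\item \label{Quotient-lift} For each colour~$A$, the set $\quot A(\quot x)$ is the image of $A(x)$. Hence walks in $X/E$ can be lifted, with any prescribed starting point in the initial class.
\item \label{Quotient-scheme} The relations~$\quot A$ are the colours of a scheme on $X/E$. It has polynomial growth if $X$ does.
\item \label{Quotient-normal} The preimage~$M$ of a normal congruence~$\quot M$ on $X/E$ is a normal congruence on~$X$, and $(X/E)/\quot M = X/M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~\eqref{Quotient-lift} restates normality. It shows that the preimage of~$\quot A$ is $AE$, which is a union of colours. If $\quot A$ meets~$\quot B$, then $A$ meets $BE$, so $A \subseteq BE$ and $\quot A \subseteq \quot B$. By symmetry, $\quot A = \quot B$. Thus the relations~$\quot A$ form a partition.

For $(x,y) \in A$, the number~$m_A$ of points of $A(x)$ in the class of~$y$ is a sum of intersection numbers, so it depends only on~$A$. Hence, for any $(x,y)$, the number of classes~$\quot z$ with $(\quot x, \quot z) \in \quot A$ and $(\quot z,\quot y) \in \quot B$ is
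\[ \frac{1}{m_A} \, \bigl| \{\, z \in A(x) \mid (z,y) \in BE \,\} \bigr| , \]
which depends only on $c(x,y)$. Since every pair in~$\quot C$ is the image of a pair in~$C$, we conclude that $X/E$ is a scheme. The remaining assertions follow from~\eqref{Quotient-lift}.
\end{proof}

\begin{lem} \label{JustInfinite}
An infinite scheme~$X$ with a generating relation~$S$ has a normal congruence~$N$ that is maximal, subject to $X/N$ being infinite.
\end{lem}

\begin{proof}
We apply Zorn's Lemma. Let $E$ be the union of a chain of normal congruences~$E_i$ with infinite quotients. Then $E$ is a normal congruence. If $X/E$ is finite, then $X \times X = S^k E$ for some~$k$. Since $S^{k+1}$ contains only finitely many colours, we have $S^{k+1} \subseteq S^k E_i$ for some~$i$. By induction, $S^n \subseteq S^k E_i$ for all~$n$, so $X/E_i$ is finite. This is a contradiction.
\end{proof}

\begin{lem} \label{LocFinExt}
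Assume
\begin{itemize}
\item $L$ is a locally finite, normal congruence on a scheme~$X$, and
\item $M$ is the preimage of a locally finite congruence on $X/L$.
\end{itemize}
Then $M$ is locally finite.
\end{lem}

\begin{proof}
Let $R \subseteq M$ be a reflexive, symmetric union of finitely many colours, and let $Y$ be the $\langle R \rangle$-class of a point~$y$. The image of~$Y$ in $X/L$ is finite. Lifting walks, we find~$k$ such that every point of~$Y$ is within $k$ $R$-steps of the $L$-class of~$y$.

Given an $R$-walk $y = y_0, \ldots, y_m$, choose $z_i$ in that class within $k$ $R$-steps of~$y_i$, with $z_0 = y$. Then $(z_i,z_{i+1}) \in L \cap R^{2k+1}$. So $z_m$ is in the $\langle L \cap R^{2k+1} \rangle$-class of~$y$, which is finite. Thus $Y$ is within $k$ $R$-steps of a finite set.
\end{proof}

The next lemma is the source of our geometric control. It says that any point of~$X$, however remote, sees a Euclidean model of a congruence class in concentric spheres.

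\begin{lem} \label{Bisector}
Assume
\begin{itemize}
\item $Y$ is a class of a congruence~$E$ on a scheme~$X$, and
\item $\pi \colon Y \to \RR^k$ is a map such that $\|\pi(y) - \pi(y')\|$ depends only on $c(y,y')$.
\end{itemize}
Then, for each $x \in X$, there exists $o_x \in \RR^k$, such that
\[ c(x,y) = c(x,y') \ \Longrightarrow \ \|\pi(y) - o_x\| = \|\pi(y') - o_x\| \qquad \text{for all $y,y' \in Y$.} \]
\end{lem}

\begin{proof}
Choose a colour~$A$ such that the finite set $U = A(x) \cap Y$ is nonempty, and let $o_x$ be the average of~$\pi$ over~$U$. For $y \in Y$, we have
\[ \sum_{z \in U} \|\pi(z) - \pi(y)\|^2 = |U| \, \|\pi(y) - o_x\|^2 + \sum_{z \in U} \|\pi(z) - o_x\|^2 . \]
For each colour $B \subseteq E$, the number of $z \in U$ with $c(z,y) = B$ is an intersection number. So the left-hand side depends only on $c(x,y)$.
\end{proof}

Finally, we record some standard facts about nilpotent groups (see Note~\ref{StandardNote}).

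\begin{defn}
A connected graph is \emph{coarsely simply connected} if there exists~$\ell$ such that every closed walk can be reduced to a constant walk by inserting and deleting closed subwalks of length at most~$\ell$.
\end{defn}

\begin{lem} \label{NilpFacts}
Let $\Gamma$ be a finitely generated, virtually nilpotent group.
\begin{enumerate}
\item \label{NilpFacts-growth} \cite{Bass} There is an integer~$d$ such that the balls of radius~$n$ in~$\Gamma$ have size comparable to~$n^d$.
\item \label{NilpFacts-csc} Every connected graph that is quasi-isometric to~$\Gamma$ is coarsely simply connected.
\item \label{NilpFacts-crystal} If\/ $\Gamma$ is infinite, then it acts by isometries on some\/~$\RR^k$ with $k \ge 1$, in such a way that the translations in its image span\/~$\RR^k$.
\end{enumerate}
\end{lem}

\section{Twin-free schemes} \label{TwinFreeSect}

Let $X$ be an infinite scheme of polynomial growth, with generating relation~$S$. Since $\beta$ does not grow exponentially, there are integers $n_j \ge j$ such that
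\[ \beta(n_j + j) / \beta(n_j - j) \to 1 . \]
Fix a nonprincipal ultrafilter~$\omega$ on the natural numbers. For $Z \subseteq X$, let
\[ \dens Z = \lim_{j \to \omega} \frac{|Z \cap B(y,n_j)|}{\beta(n_j)} . \]
This is a finitely additive probability measure, and the choice of~$n_j$ makes it independent of the centre~$y$. We make such choices once for each scheme that arises. No compatibility between them is needed.

\begin{defn}
For $y,y' \in X$, let
\[ Z(y,y') = \{\, x \in X \mid c(x,y) = c(x,y') \,\} . \]
We say that $y$ and~$y'$ are \emph{twins} if $\dens Z(y,y') > 0$. The scheme is \emph{twin-free} if no two distinct points are twins.
\end{defn}

Since $|Z(y,y') \cap B(y,n)|$ is a sum of intersection numbers, the function $\dens Z(y,y')$ is radial. So the pairs of twins form a union of colours. We write $T(X)$ for the congruence that they generate.

\begin{rem}
For a finite scheme, $|Z(y,y')|$ is the \emph{indistinguishing number} of M.\,Muzychuk and I.\,Ponomarenko \cite{MuzPon}, which goes back to L.\,Babai \cite{Babai}. The next proof is a local version of a known argument for finite schemes in which this number is small (cf.\ \cite{MuzPon} and \cite[\S8]{Ponomarenko}).
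\end{rem}

\begin{prop} \label{TwinFree}
Assume
\begin{itemize}
\item $X$ is an infinite, twin-free scheme of polynomial growth,
\item $X'$ is a scheme whose colours are identified with those of~$X$, in a way that preserves the intersection numbers, and
\item $y,z \in X$ and $y',z' \in X'$, with $c(y,z) = c(y',z')$.
\end{itemize}
Then some colour-preserving bijection $X \to X'$ maps $(y,z)$ to $(y',z')$. In particular, the colours of~$X$ are the orbits of $\Aut X$ on ordered pairs.
\end{prop}

\begin{proof}
The intersection numbers determine the diagonal, the reverse of each colour, and the colours in~$S^n$. So $S$ also generates~$X'$, and pairs of the same colour are at the same distance.

Fix $r \ge \dist(y,z)$. Finitely many sets of density zero cannot cover~$X$, so there exists $x \in X$ such that $c(x,\cdot)$ is injective on $B(y,3r)$. Since $c(y,z) = c(y',z')$, there exists $x' \in X'$ with
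\[ c(x',y') = c(x,y) \quad \text{and} \quad c(x',z') = c(x,z) . \]
For all colours $A$ and~$B$, there are as many points~$w$ with $c(x,w) = A$ and $c(w,y) = B$ as there are points~$w'$ with $c(x',w') = A$ and $c(w',y') = B$. Hence $c(x',\cdot)$ is injective on $B(y',3r)$, and there is a bijection $\alpha \colon B(y,3r) \to B(y',3r)$, such that
\[ c \bigl( x',\alpha(w) \bigr) = c(x,w) \quad \text{and} \quad c \bigl( \alpha(w),y' \bigr) = c(w,y) . \]
Injectivity of $c(x',\cdot)$ implies $\alpha(y) = y'$ and $\alpha(z) = z'$.

Let $u,w \in B(y,r)$. Since $(x,w)$ and $\bigl( x',\alpha(w) \bigr)$ have the same colour, there exists~$u'$ with $c(x',u') = c(x,u)$ and $c \bigl( u',\alpha(w) \bigr) = c(u,w)$. This point is within distance~$2r$ of $\alpha(w)$, so it lies in $B(y',3r)$. Therefore $u' = \alpha(u)$.

Thus, for every large~$r$, there is a colour-preserving bijection $B(y,r) \to B(y',r)$ that maps $(y,z)$ to $(y',z')$. The balls are finite, so K\H{o}nig's Lemma completes the proof.
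\end{proof}

\section{Schemes that may have twins} \label{TwinSect}

In this section, we prove Theorem~\ref{MainThm}. Until the final proof, $X$~is an infinite scheme of polynomial growth, with generating relation~$S$.

\begin{lem} \label{TNormal}
The congruence $T(X)$ is normal.
\end{lem}

\begin{proof}
Let $y$ and~$y'$ be twins, let $A$ be a colour, and let $w \in A(y)$. If $c(x,y) = c(x,y')$, then there exists $w' \in A(y')$ with $c(x,w') = c(x,w)$. This means
\[ Z(y,y') \subseteq \bigcup_{w' \in A(y')} Z(w,w') . \]
The union is finite, so $w$ has a twin in $A(y')$. Now apply this along a chain of twins.
\end{proof}

\begin{prop} \label{InfiniteQuotient}
The quotient $X/T(X)$ is infinite.
\end{prop}

The proof transfers some of the analysis of random walks from groups to schemes. Step~\ref{HarmonicStep} is the harmonic map of N.\,Mok and of N.\,Korevaar and R.\,Schoen, constructed from the heat flow (cf.\ \cite{LeePeres}). For groups, the limit in Step~\ref{VarianceStep} is studied in \cite{Ozawa,ErschlerOzawa}. Step~\ref{EntropyStep} is N.\,Ozawa's entropy argument \cite{Ozawa}, which builds on \cite{ErschlerKarlsson}.

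\begin{notation*}
Let $P$ be the transition matrix of the lazy random walk on $(X,S)$, which stays put with probability~$1/2$ and otherwise moves to a uniformly chosen neighbour. Then $P$ is radial and symmetric, and $0 \le P \le I$ on $\ell^2(X)$. Let $\Delta = P - I$. A function~$f$ on~$X$ is \emph{harmonic} if $\Delta f = 0$.
\end{notation*}

\begin{Step} \label{HarmonicStep}
There is a harmonic map~$\pi$ from~$X$ to a real Hilbert space~$\HH$, such that $\psi(x,y) = \|\pi(x) - \pi(y)\|^2$ is radial, and $\sum_y P(x,y) \, \psi(x,y) = 1$ for all~$x$.
\end{Step}

\begin{proof}
Let $m$ be the spectral measure on $[0,1]$ with $\int t^n \, dm = P^n(x,x)$. It does not depend on~$x$. It has no atom at~$1$, because an infinite, connected graph has no nonzero harmonic function in~$\ell^2$. On the other hand, the Cauchy--Schwarz inequality yields $P^{2n}(x,x) \ge 1/\beta(n)$, so $1$ is in the support of~$m$. Therefore
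\[ e_n = \int (1-t) \, t^{2n} \, dm > 0 \quad \text{and} \quad \frac{1}{e_n} \int (1-t)^2 \, t^{2n} \, dm \to 0 . \]

Fix $o \in X$, and define $\pi_n \colon X \to \ell^2(X)$ by
\[ \pi_n(x) = \frac{P^n(x,\cdot) - P^n(o,\cdot)}{\sqrt{2e_n}} . \]
The function
\[ \|\pi_n(x) - \pi_n(y)\|^2 = \frac{P^{2n}(x,x) - P^{2n}(x,y)}{e_n} \]
is radial, and its average with respect to $P(x,\cdot)$ is~$1$. In particular, the maps~$\pi_n$ are uniformly Lipschitz. Also,
\[ \|\Delta \pi_n(x)\|^2 = \frac{1}{2e_n} \int (1-t)^2 \, t^{2n} \, dm \to 0 . \]
So we may let $\pi(x)$ be the class of the sequence $\bigl( \pi_n(x) \bigr)$ in an ultrapower~$\HH$ of $\ell^2(X)$.
\end{proof}

\begin{Step} \label{VarianceStep}
For every $v \in \HH$, there is a number $q(v)$, such that
\[ \frac1n \sum_z P^n(x,z) \, \langle \pi(z) - \pi(x), v \rangle^2 \to q(v) \quad \text{uniformly for $x \in X$.} \]
\end{Step}

\begin{proof}
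Let $Q = \Delta(\pi \otimes \pi)$, which is a map from~$X$ to the Hilbert space $\HH \otimes \HH$. We first show that $\langle Q(x), Q(y) \rangle$ is radial. Write
\[ \psi(x,y) = a(x) + a(y) - 2 b(x,y), \]
where $a(x) = \|\pi(x)\|^2$ and $b(x,y) = \langle \pi(x), \pi(y) \rangle$. By Step~\ref{HarmonicStep}, we have $\Delta a = 1$, and $b$~is harmonic in each variable. Square the displayed equation, and apply $\Delta$ in both variables. Only the terms $2a(x)a(y)$ and $4b(x,y)^2$ contribute, so
\[ \Delta_x \Delta_y \bigl( \psi(x,y)^2 \bigr) = 2 + 4 \langle Q(x), Q(y) \rangle . \]
The left-hand side is a product of three radial matrices, which proves the claim.

Let $V$ be the linear span of the maps $P^j Q$, for $j \ge 0$. By the claim, $\langle \Phi(x), \Phi'(x) \rangle$ does not depend on~$x$, for all $\Phi,\Phi' \in V$. This defines an inner product on~$V$, and $P$ is a contraction of~$V$, by convexity of the norm. Applying the mean ergodic theorem in the completion of~$V$, we see that the averages
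\[ M_n = \frac1n \sum_{j=0}^{n-1} P^j Q \]
converge uniformly on~$X$. Their limit~$M$ is harmonic, and $\|M(x)\|$ is constant. Since Hilbert space is strictly convex and $X$ is connected, this implies that $M$ is constant.

Finally, $nM_n = P^n(\pi \otimes \pi) - \pi \otimes \pi$. Since $\pi$ is harmonic, the expression in the statement is therefore equal to $\langle M_n(x), v \otimes v \rangle$. So we may let $q(v) = \langle M, v \otimes v \rangle$.
\end{proof}

\begin{Step} \label{EntropyStep}
If $v = \pi(y) - \pi(y')$ is nonzero, then $q(v) > 0$.
\end{Step}

\begin{proof}
Let $\mu = P^n(y,\cdot)$ and $\mu' = P^n(y',\cdot)$, and let
\[ D_n = \sum_z \frac{\bigl( \mu(z) - \mu'(z) \bigr)^2}{\mu(z) + \mu'(z)} , \]
where the sum is over the support of $\mu + \mu'$. Since $\pi$ is harmonic, we have
\[ \|v\|^2 = \sum_z \bigl( \mu(z) - \mu'(z) \bigr) \langle \pi(z) - \pi(y), v \rangle . \]
Hence the Cauchy--Schwarz inequality and Step~\ref{VarianceStep} yield
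\[ \|v\|^4 \le D_n \sum_z \bigl( \mu(z) + \mu'(z) \bigr) \langle \pi(z) - \pi(y), v \rangle^2 = nD_n \bigl( 2q(v) + o(1) \bigr) . \]
So it suffices to show that $nD_n$ has a bounded subsequence.

Let $h_n$ be the entropy of $P^n(x,\cdot)$. It does not depend on~$x$, because $P^n$ is radial. The second derivative of $-t \log t$ is at most $-1/s$ on $(0,s]$, so the entropy of $(\mu + \mu')/2$ is at least $h_n + D_n/8$. Let
\[ r = \dist(y,y') \quad \text{and} \quad \lambda = \min \bigl\{ P^r(y,y), P^r(y,y') \bigr\} > 0 . \]
Then $P^{n+r}(y,\cdot)$ is a convex combination of $(\mu + \mu')/2$, with weight~$2\lambda$, and of measures of the form $P^n(w,\cdot)$. By concavity of entropy,
\[ h_{n+r} \ge h_n + \lambda D_n / 4 . \]
Since $h_n \le \log \beta(n) = O(\log n)$, we conclude that $\sum_{j=1}^J D_{jr} = O(\log J)$. Therefore $j D_{jr}$ does not tend to infinity.
\end{proof}

\begin{Step}
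Completion of the proof of Proposition~\ref{InfiniteQuotient}.
\end{Step}

\begin{proof}
Since $P^n \|\pi\|^2 = \|\pi\|^2 + n$, the map~$\pi$ takes infinitely many values. So it suffices to show that $y$ and~$y'$ are not twins when $v = \pi(y) - \pi(y')$ is nonzero. Let
\[ f(x) = \bigl\langle \pi(x) - \tfrac12 \bigl( \pi(y) + \pi(y') \bigr), v \bigr\rangle . \]
This function is harmonic, and is $K$-Lipschitz for some $K > 0$. It vanishes on $Z(y,y')$, because $\psi$ is radial. By Steps \ref{VarianceStep} and~\ref{EntropyStep}, there exists~$\ell$ such that
\[ \sum_z P^\ell(x,z) \bigl( f(z) - f(x) \bigr)^2 \ge 1 \quad \text{for all $x \in X$.} \]
Let $g = P^\ell |f| - |f|$. Then $g \ge 0$ everywhere, since $f$ is harmonic. The displayed inequality shows that $g(x) \ge 1/(K\ell)$ whenever $f(x) = 0$.

Now sum $g$ over $B = B(y,n)$. Since $P^\ell$ is symmetric, the pairs inside~$B$ cancel, so
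\[ \sum_{x \in B} g(x) = \sum_{x \in B, \, z \notin B} P^\ell(x,z) \bigl( |f(z)| - |f(x)| \bigr) \le K\ell \bigl( \beta(n) - \beta(n - \ell) \bigr) . \]
Therefore $|Z(y,y') \cap B| \le K^2\ell^2 \bigl( \beta(n) - \beta(n - \ell) \bigr)$. Taking $n = n_j$, we obtain $\dens Z(y,y') = 0$.
\end{proof}

We can now find a homogeneous line in any infinite graph of twins, and count along it.

\begin{prop}[cf.\ {\cite[Prop.~4.1]{MMV}}] \label{TLocFin}
The congruence $T(X)$ is locally finite.
\end{prop}

\begin{proof}
Suppose not. Then there is a reflexive, symmetric union~$R$ of finitely many colours, all consisting of pairs of twins, such that $\langle R \rangle$ has an infinite class~$Y$. Since $R \subseteq S^r$ for some~$r$, the scheme~$Y$ has polynomial growth.

Let $N$ be a normal congruence on~$Y$ as in Lemma~\ref{JustInfinite}, and let $W = Y/N$. By Lemma~\ref{TNormal} and Proposition~\ref{InfiniteQuotient}, the congruence $T(W)$ is normal and has infinite quotient. The maximality of~$N$ therefore implies that $W$ is twin-free. So Proposition~\ref{TwinFree} tells us that the colours of~$W$ are the orbits of $\Aut W$ on ordered pairs.

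By Theorem~\ref{Trofimov} and Lemma~\ref{NilpFacts}\eqref{NilpFacts-crystal}, the group $\Aut W$ acts by isometries on some~$\RR^k$ with $k \ge 1$, such that the translations in its image span~$\RR^k$, and the stabilizer of a point of~$W$ has finite image. This stabilizer fixes a point of~$\RR^k$, so there is an equivariant map $W \to \RR^k$. Let $\pi \colon Y \to \RR^k$ be its composition with the quotient map. Then $\pi$ is not constant, and $\|\pi(y) - \pi(y')\|$ depends only on $c(y,y')$.

Since $R$ generates~$Y$, there is a pair $(y,y')$ in~$Y$, of some colour $C \subseteq R$, such that $v = \pi(y) - \pi(y')$ is nonzero. Choose $t \in \Aut W$ that acts on~$\RR^k$ as translation by a vector~$u$ with $\langle u, v \rangle > 0$. For each $i \in \ZZ$, the pair $\bigl( t^i \quot y, t^i \quot{y'} \bigr)$ has colour~$\quot C$, so it is the image of a pair $(y_i,y_i')$ of colour~$C$ in~$Y$. These pairs lie along two parallel lines:
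\[ \pi(y_i) = \pi(y) + iu \quad \text{and} \quad \pi(y_i') = \pi(y') + iu . \]

Consider the subsets $Z(y_i,y_i')$ of the original scheme~$X$. If $x \in Z(y_i,y_i')$, then the point~$o_x$ of Lemma~\ref{Bisector} is equidistant from $\pi(y_i)$ and $\pi(y_i')$. This means
\[ \langle o_x, v \rangle = \tfrac12 \langle \pi(y) + \pi(y'), v \rangle + i \langle u, v \rangle . \]
The right-hand side is a strictly increasing function of~$i$, so the sets $Z(y_i,y_i')$ are pairwise disjoint. However, there are infinitely many of them, and they all have the same positive density, because $C$ consists of pairs of twins. This is impossible.
\end{proof}

To pass from locally finite congruences to finite classes, we use a counting argument that J.\,Milnor \cite{Milnor} introduced for groups.

\begin{lem} \label{FinGen}
Let $L$ be a normal congruence on~$X$, such that the graph $(X/L, \quot S)$ is coarsely simply connected. Then $L$ is generated by finitely many colours.
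\end{lem}

\begin{proof}
Let $\ell$ be as in the definition of coarse simple connectivity, and let $L_r = \langle L \cap S^r \rangle$.

We claim that $L_r = L_{r+2}$ for some $r \ge \ell$. If not, let $r_i = \ell + 2i$, and, for each $i \ge 1$, choose a colour $C_i \subseteq L \cap S^{r_i}$ that is not in~$L_{r_{i-1}}$. Then the $L_{r_m}$-class of any point~$y$ has at least $2^m$ points within distance $r_1 + \cdots + r_m$ of~$y$. (Use induction, applied both to~$y$ and to a point of $C_m(y)$. These two points lie in different classes of~$L_{r_{m-1}}$.) Since $r_1 + \cdots + r_m = O(m^2)$, this contradicts polynomial growth.

Fix such an~$r$, and write $y \approx y'$ for $(y,y') \in L_r$. Suppose that $y \approx y'$, and that $w \in B(y,1)$ and $w' \in B(y',1)$ are in the same $L$-class. We show $w \approx w'$. Choose a sequence $y = y_0, \ldots, y_m = y'$ with $m \ge 1$ and $(y_i,y_{i+1}) \in L \cap S^r$. By normality, there are points $w_i \in B(y_i,1)$ in the $L$-class of~$w$, and we may take $w_0 = w$ and $w_m = w'$. Then $(w_i,w_{i+1}) \in L \cap S^{r+2} \subseteq L_r$, as desired.

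It follows that if two lifts of a walk in $X/L$ start in the same $L_r$-class, then they end in the same $L_r$-class. Also, any lift of a closed walk of length at most~$\ell$ ends in the $L_r$-class where it started, since $\ell \le r$. Hence, inserting or deleting such a closed subwalk does not change the $L_r$-class in which a lift ends. By the choice of~$\ell$, every lift of every closed walk ends in the $L_r$-class where it started. Any two points of an $L$-class are joined by such a lift, so $L = L_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
If $X$ is finite, let $F = X \times X$. Otherwise, use Zorn's Lemma to choose a maximal locally finite, normal congruence~$L$. Lemma~\ref{LocFinExt} implies that $X/L$ is infinite. By Lemma~\ref{TNormal}, Proposition~\ref{TLocFin}, and Lemma~\ref{LocFinExt}, the preimage of $T(X/L)$ is normal and locally finite, so it is equal to~$L$. Thus $X/L$ is twin-free. By Proposition~\ref{TwinFree}, its colours are the orbits of $G = \Aut(X/L)$ on ordered pairs.

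Theorem~\ref{Trofimov} and Lemma~\ref{NilpFacts}\eqref{NilpFacts-csc} show that the graph $(X/L,\quot S)$ is coarsely simply connected. So $L$ is generated by finitely many colours, by Lemma~\ref{FinGen}. Since $L$ is locally finite, its classes are finite.

Let $\Lambda$ be the normal subgroup of~$G$ that is given by Theorem~\ref{Trofimov}. The partition of $X/L$ into $\Lambda$-orbits is $G$-invariant, so it is a congruence. It is normal, because $A(\lambda y) = \lambda A(y)$ for $\lambda \in \Lambda$. Let $F$ be its preimage in~$X$, and let $\Gamma$ be the group induced by~$G$ on $X/F$. Then $F$ has finite classes. The colours of $X/F$ are the images of the orbits of~$G$ on pairs, which are the orbits of~$\Gamma$ on pairs. The other properties of~$\Gamma$ are part of Theorem~\ref{Trofimov}.
\end{proof}

\section{Graphs and Schur rings} \label{ApplSect}

\begin{defn} \label{WLDefn}
For vertices $x$ and~$y$ of a connected, locally finite graph, let $c_0(x,y) = \dist(x,y)$. Inductively, let $c_{k+1}(x,y)$ consist of $c_k(x,y)$, together with the function
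\[ (a,b) \mapsto \bigl| \{\, z \mid c_k(x,z) = a, \ c_k(z,y) = b \,\} \bigr| . \]
The \emph{Weisfeiler--Leman colour} of $(x,y)$ is the sequence $c(x,y) = \bigl( c_k(x,y) \bigr)_{k \ge 0}$, and the colour of a vertex~$x$ is $c(x,x)$. (The usual algorithm starts from adjacency, but it computes distances along the way. Starting from distance keeps all of the counts finite.)
\end{defn}

By induction on~$k$, the colour $c(x,y)$ determines $c(y,x)$, $c(x,x)$, and $c(y,y)$. It also determines the number of vertices~$z$ with prescribed colours $c(x,z)$ and $c(z,y)$. Indeed, the set of these vertices is a decreasing intersection of finite sets whose sizes are recorded in $c(x,y)$. Hence the vertices of any one colour form a scheme.

\begin{proof}[Proof of Theorem~\ref{GraphThm}]
Let $X$ be the set of vertices of one colour. The valency of a vertex and its distance from~$X$ are determined by its colour. So $\Sigma$ has bounded valency, and every vertex is within some fixed distance~$r$ of~$X$. The pairs in~$X$ at distance at most $2r+1$ therefore form a generating relation, whose graph is quasi-isometric to~$\Sigma$ and has polynomial growth.

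Let $F$ and~$\Gamma$ be as in Theorem~\ref{MainThm}. Since $F$ consists of finitely many colours, $X$ is quasi-isometric to $X/F$. The group~$\Gamma$ acts transitively on this graph, with finite stabilizers, so $X/F$ is quasi-isometric to~$\Gamma$, and hence to a nilpotent subgroup of finite index. Now apply Lemma~\ref{NilpFacts}\eqref{NilpFacts-growth}.
\end{proof}

If a scheme on a group~$G$ is invariant under left-translations, then each of its congruences is the partition of~$G$ into the left cosets of a subgroup. This applies to the Weisfeiler--Leman colours of a Cayley graph. It also applies to the scheme of a Schur ring, in which the colour of $(x,y)$ is given by the basic set that contains $x^{-1} y$.

\begin{proof}[Proof of Corollary~\ref{Identify}]
We may assume that the group is infinite. Let $X$ be the scheme of Weisfeiler--Leman colours of~$\Sigma$. By Proposition~\ref{TLocFin}, the congruence $T(X)$ corresponds to a locally finite subgroup. The group is torsion-free, so $X$ is twin-free. A graph with the same colours has only one colour of vertex, so it gives a scheme with the same intersection numbers. Proposition~\ref{TwinFree} provides a bijection that preserves colours, and therefore preserves adjacency.
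\end{proof}

For Schur rings, we need the following result.

\begin{thm}[Morris--Morris--Verret {\cite[Thm.~1.11]{MMV}}] \label{Affine}
Let $N$ be the torsion subgroup of a finitely generated, nilpotent group~$G$. Then every automorphism of a connected Cayley graph of finite valency on~$G$ induces a permutation of $G/N$, which is the composition of a group automorphism and a translation.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{SchurTorsion}]
Let $U$ be a finite, symmetric union of basic sets that generates~$G$. Let $K$ be the group of all automorphisms of $G/N$ that preserve the image of each basic set. Then $K$ is finite, since it acts faithfully on the image of~$U$. We will show that $gN$ and $g'N$ are in the same $K$-orbit whenever $g$ and~$g'$ are in the same basic set. This proves both assertions, since the identity of $G/N$ is fixed by~$K$.

The scheme of the Schur ring has polynomial growth, so Theorem~\ref{MainThm} provides $F$ and~$\Gamma$. The classes of~$F$ are the left cosets of a finite subgroup~$H$, and $H \subseteq N$. The pairs $(H,gH)$ and $(H,g'H)$ have the same colour, so some $\gamma \in \Gamma$ fixes~$H$ and maps $gH$ to~$g'H$.

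Choose any permutation~$\varphi$ of~$G$ that induces~$\gamma$ on $G/H$. For each basic set~$D$, the relation $x^{-1} y \in HDH$ is the preimage of a colour of $G/H$, so $\varphi$ preserves it. In particular, $\varphi$ is an automorphism of $\Cay \bigl( G; HUH \smallsetminus \{e\} \bigr)$. Since $\varphi(e) \in H \subseteq N$, Theorem~\ref{Affine} shows that $\varphi$ induces a group automorphism~$\alpha$ of $G/N$. We have
\[ \varphi(HDH) = \varphi(e) \, HDH = HDH , \]
and $HDH$ has the same image in $G/N$ as~$D$. So $\alpha \in K$. Finally, $\alpha(gN) = g'N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SchurThm}]
Let $g$ and~$g'$ be in the same basic set of a Schur ring over the torsion-free, locally nilpotent group~$G$. For each finite union~$U$ of basic sets that contains~$g$, the subgroup $\langle U \rangle$ is a union of basic sets. It is also finitely generated, torsion-free, and nilpotent.

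Let $K_U$ be the set of automorphisms of $\langle U \rangle$ that preserve each of its basic sets, and map $g$ to~$g'$. This set is finite, and it is nonempty by Theorem~\ref{SchurTorsion}. The sets~$K_U$ form an inverse system under restriction, so their inverse limit is nonempty. Any element of the limit is an automorphism of~$G$ that preserves every basic set, and maps $g$ to~$g'$. Hence the Schur ring is an orbit ring.

For $G = \ZZ^n$, the group of automorphisms is finite, by Theorem~\ref{SchurTorsion}. Conversely, the orbits of any finite group of automorphisms are the basic sets of a Schur ring.
\end{proof}

\appendix

\section{Notes for the referee}

\begin{aid} \label{TreeNote}
In the second part of Example~\ref{Examples}, any two vertices are joined by a unique shortest chain of copies of~$\Theta$. Colour the pair by listing, for each copy in the chain, whether it is red or blue, and whether the vertices of entry and exit are adjacent. Sorting third vertices by the place where they branch off from the chain expresses the intersection numbers in terms of those of~$\Theta$. So we have a scheme. Its automorphism group is not transitive, because an automorphism that moves a vertex within its red copy restricts to an automorphism of~$\Theta$.

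Suppose a normal congruence contains a pair $(y,y')$ whose chain has length $m \ge 1$. If $m$ is even, then repeating the colour of this pair gives chains of unbounded length. If $m$ is odd, then the chain begins and ends with the same kind of copy, say red. Applying normality to the blue neighbours of $y$ and~$y'$ gives a pair in the congruence whose chain has length $m+2$, and this can be repeated. In both cases, the classes are infinite. So the diagonal is the only candidate for~$F$.
\end{aid}

\begin{aid} \label{StandardNote}
A finitely generated, virtually nilpotent group is finitely presented, so its Cayley graphs of finite valency are coarsely simply connected. This property is invariant under quasi-isometry (cf.\ \cite[Prop.~I.8.24]{BridsonHaefliger} and its proof), which gives Lemma~\ref{NilpFacts}\eqref{NilpFacts-csc}.

For Lemma~\ref{NilpFacts}\eqref{NilpFacts-crystal}, let $N$ be a normal, nilpotent subgroup of finite index in~$\Gamma$. Since $N$ is infinite, its largest torsion-free, abelian quotient is~$\ZZ^k$ with $k \ge 1$. So $\Gamma$ maps onto an extension of~$\ZZ^k$ by the finite group $\Gamma/N$. Because $H^2(\Gamma/N; \RR^k) = 0$, this extension embeds in $\RR^k \rtimes (\Gamma/N)$. The latter group acts on~$\RR^k$ by isometries of any $\Gamma/N$-invariant inner product, and $\ZZ^k$ acts by translations.
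\end{aid}

\begin{aid} \label{GaloisNote}
Here is a direct proof of Theorem~\ref{SchurThm} for $G = \ZZ^n$, written multiplicatively. Let $\mathcal A$ be a Schur ring over~$G$, and let $D$ be a basic set. By the multiplier theorem of Schur and Wielandt (see the end of \cite[\S2]{BBM}), the power sums $\sum_{g \in D} g^m$ belong to~$\mathcal A$. Newton's identities show that $\prod_{g \in D} (t - g)$ has its coefficients in~$\mathcal A$. Hence the fraction field of~$\QQ G$ is a finite Galois extension of the fraction field of~$\mathcal A$. Its Galois group~$K$ preserves each basic set, and therefore acts on~$G$ by automorphisms.

Let $f$ be the sum of a $K$-orbit in~$G$. Since $f$ is fixed by~$K$, we have $af = b$ for some $a,b \in \mathcal A$ with $a \ne 0$. Let $p \colon \QQ G \to \mathcal A$ be the orthogonal projection, which averages the coefficients over each basic set. It is $\mathcal A$-linear, because $\mathcal A$ is closed under the adjoint $g \mapsto g^{-1}$. Thus $a \, p(f) = b = af$. Since $\QQ G$ is a domain, this means $f = p(f) \in \mathcal A$. So each $K$-orbit is a whole basic set.
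\end{aid}

\end{document}
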